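\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\tG}{\tilde G}
\newcommand{\tf}{\tilde f}
\newcommand{\tpi}{\tilde\pi}
\newcommand{\fr}{\mathfrak}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\GL}{\mathrm{GL}}

\title{A local Shimura correspondence for covers of split $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
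\maketitle

\section{Introduction}

\subsection{Background and earlier work}
Let $G$ be a split reductive group over a $p$-adic field $F$, and let $\tG$ be a central extension of $G$ by the $n$-th roots of unity. A Shimura correspondence relates the genuine representations of $\tG$ to the representations of a linear group through an identity of characters. It is the natural route to a Langlands correspondence for $\tG$, and it is needed for most computations with genuine representations.

For example, in Patel's thesis \cite{Pat} the branching multiplicities for a double cover of $\GL_2$ are measured by spaces of Whittaker functionals. On a cover these spaces can have large dimension. Theorem 4.1.2 of \cite{Pat} extends the theorem of M{\oe}glin and Waldspurger \cite{MW} to all covers, and so identifies their dimensions with coefficients in the character expansion. The problem of finding the characters remains.

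Flicker \cite{Fl} solved it for $\GL_2$. Kazhdan and Patterson \cite{KP1,KP2} proposed a character identity for covers of $\GL_r$, which was established in \cite{FK}; see also \cite{Zou}. The case of that work which concerns us is the following.

\begin{theorem}[Flicker--Kazhdan]
Let $\tG$ be a Kazhdan--Patterson cover of $\GL_r(F)$ satisfying hypothesis {\rm(H)} below. Then the identity \eqref{lift} defines a bijection from the discrete series of $\GL_r(F)$ with central character trivial on $\mu_n$ onto the genuine discrete series of $\tG$.
\end{theorem}

The proof uses multiplicity one and rigidity for automorphic forms on $\GL_r$, which fail for general groups. Character identities are also known for the double cover of the symplectic group \cite{Li1} and for real simply laced groups \cite{AH}. For general $p$-adic groups, Savin \cite{Sav} compared the Iwahori--Hecke algebras when $p\nmid n$. Whittaker dimensions and wavefront sets of Iwahori-spherical representations are studied in \cite{GGK,KOW,GW,Kar}, again with $p\nmid n$. When $p\mid n$, even the types for tori are recent \cite{KT}. We know of no earlier correspondence that covers all discrete series of a general group.

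\subsection{The problem and the results}
Let $F$ be a finite extension of $\mathbb Q_p$ containing $\mu_n$, where $n>1$. Let $G$ be split, connected and reductive of rank $r$, with simply connected derived group. Let $T$ be a split maximal torus, $Y$ its cocharacter lattice, $W$ the Weyl group and $Z$ the connected centre. Let $\tG$ be the $n$-fold Brylinski--Deligne cover \cite{BD} attached to a $W$-invariant quadratic form $Q$ on $Y$, with bilinear form $B$. We assume throughout that
\[
n\ \text{is prime to}\ 2\,|W|\det B. \tag{H}
\]
For the Matsumoto cover of an almost simple group of any type, (H) says only that $n$ is prime to $|W|$.

Write $R(G)$ and $R(\tG)$ for the Grothendieck groups, with complex coefficients, of representations of finite length of $G$ and of genuine ones of $\tG$. Put $\Phi_\pi=|D|^{1/2}\Theta_\pi$, where $\Theta_\pi$ is the character and $D$ the Weyl discriminant. For $h\in G$ let $h^{[n]}\in\tG$ be the $n$-th power of any lift of $h$. We shall see that a regular $n$-th power $g=h^n$ has the canonical lift $h^{[n]}$, and that genuine characters vanish above all other regular elements. So we regard a genuine character as a function on the regular $n$-th powers in $G$.

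\begin{theorem}\label{A}
For every $\pi\in R(G)$ there is a unique $\Psi\pi\in R(\tG)$ such that
\begin{equation}\label{lift}
\Phi_{\Psi\pi}(g)=|n|^{-r/2}\sum_{h\in G,\ h^n=g}\Phi_\pi(h)
\end{equation}
for every regular $n$-th power $g$. The map $\Psi:R(G)\to R(\tG)$ is surjective and commutes with parabolic induction and Jacquet functors. It preserves the elliptic pairing of representations with a given unitary central character trivial on $Z[n]$.
\end{theorem}

There is no restriction on $p$ here. In particular $p$ may divide $n$.

\begin{theorem}\label{B}
Suppose that $p\nmid n$. Then $\Psi$ is a bijection from the discrete series of $G$ with central character trivial on $Z[n]$ onto the genuine discrete series of $\tG$. It takes supercuspidal representations to supercuspidal ones. If $G$ is semisimple, it preserves formal degrees.
\end{theorem}

Theorem \ref{B} applies to the Levi subgroups of $G$ as well. With the Langlands classification, it attaches to every irreducible genuine representation an essentially square integrable representation of a linear Levi subgroup, up to conjugacy. Any Langlands parametrization for the linear groups therefore gives one for $\tG$. For instance, \cite{GS} now gives parameters for all irreducible genuine representations of the cover of $G_2$ of any degree prime to $6p$.

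We return to Whittaker models. For $\zeta\in T[n]$ the centralizer $M_\zeta$ is a Levi subgroup. Put $D_\zeta=\det(1-\Ad\zeta\mid\fr g/\fr m_\zeta)$, and let $c_\pi(\zeta,\cdot)$ be the coefficients in the expansion of $\Theta_\pi$ at $\zeta$. A regular nilpotent orbit $\cO\subset\fr g$ determines a Whittaker datum, whose space of functionals we call $\Wh_\cO$. It also determines the regular nilpotent orbit $\cO_\zeta\subset\fr m_\zeta$ from which it is induced. We extend $\dim\Wh_\cO$ linearly to $R(\tG)$.

\begin{theorem}\label{C}
For every $p$ the following hold.
\begin{enumerate}
\item For $\pi\in R(G)$,
\[
\dim\Wh_\cO(\Psi\pi)=|n|^{-r/2}\sum_{\zeta\in T[n]/W}|D_\zeta|^{1/2}\,c_\pi(\zeta,n\cO_\zeta).
\]
\item The lift $\theta=\Psi(\mathbf 1)$ of the trivial representation is irreducible, and is a theta representation. Near the identity,
\[
\Theta_\theta=\sum_{\zeta\in T[n]/W}|n|^{-\dim M_\zeta/2}\,|D_\zeta|^{1/2}\ \Theta_{i_{M_\zeta}(\mathbf 1)},
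\]
where $i_M$ denotes parabolic induction.
\end{enumerate}
\end{theorem}

Since $\Psi$ is surjective, part 1 expresses the Whittaker dimension of every genuine representation in terms of characters of the linear group.

\subsection{Strategy of the proofs}
Under (H), the centralizer of $h$ is a Levi subgroup of the centralizer of $h^n$. Orbital integrals can then be transferred without endoscopy, as in \cite{FK}. A comparison of simple trace formulas produces many infinite sums of characters whose lifts are sums of characters. A duality argument and a bound on depth then give Theorem \ref{A}. This part follows ideas of Kazhdan \cite{Kaz} and Arthur \cite{A96}.

Without rigidity, the trace formula does not show that a discrete series lifts to a single representation. We prove this locally. Since $\Psi$ is an isometry, it is enough to show that its matrix entries are integers. The power map $h\mapsto h^{[n]}$ acts as an Adams operation on the Euler--Poincar\'e functions of Schneider and Stuhler \cite{SS}, and this shows that the entries lie in $\Z[1/n]$. At the primes dividing $n$ we use Smith theory, in the spirit of Treumann and Venkatesh \cite{TV}, to show that they also lie in $\Z[1/|W|]$.

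\subsection{What is left open}
Hypothesis (H) excludes covers of even degree, including the one in \cite{Pat}. Without (H), endoscopic terms must enter. When $p\mid n$ we prove that $\Psi\pi$ is irreducible only for the trivial and Steinberg representations.

\begin{question}
Does the bijection of Theorem \ref{B} hold when $p$ divides $n$?
\end{question}

\section{Preliminaries}

\subsection{Notation}
We use the same letter for a group and its $F$-points, and fix an embedding $\mu_n\subset\C^\times$. For an abelian group $A$ we write $A[n]$ for the $n$-torsion and $A^n$ for the $n$-th powers. Centralizers $G_h$ of semisimple elements are connected, since the derived group is simply connected. For the same reason $Q$ determines the Brylinski--Deligne extension, over any field \cite[\S2]{GG}.

Levi subgroups $M$ satisfy the same hypotheses as $G$. We write $Z_M$ for the connected centre of $M$, and put $z=\dim Z$. For a parabolic subgroup $P=MN$, the functors $i_M$ and $r_P$ are normalized. An element of $M$ \emph{contracts} $\fr n$ if its eigenvalues on $\fr n$ have absolute value less than $1$. Unipotent subgroups lift canonically to $\tG$, and for small $X$ we lift $\exp X$ to $\exp(X/n)^{[n]}$.

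\subsection{Tori and canonical lifts}

\begin{lemma}\label{levi}
Let $k$ be a field of characteristic zero containing $\mu_n$.
\begin{enumerate}
\item If $S$ is a maximal torus of $G_k$, then $S(k)[n]$ lies in the maximal split subtorus of $S$. In particular $S(k)[n]=Z(k)[n]$ if $S$ is elliptic.
\item If $h\in G(k)$ is semisimple, then $G_h$ is the Levi factor of a parabolic $k$-subgroup of $G_{h^n}$.
\end{enumerate}
\end{lemma}
\begin{proof}
If a group of order prime to $n$ acts on a lattice $\Lambda$, every invariant in $\Lambda/n\Lambda$ lifts to an invariant in $\Lambda$. The Galois group acts on the cocharacters of $S$ through a subgroup of $W$, and part 1 follows.

For part 2 choose $S$ containing $h$, and let $\Lambda$ be the coweight lattice of $L=G_{h^n}$. The map $\alpha\mapsto\alpha(h)\in\mu_n$ on the roots of $L$ defines an element of $\Lambda/n\Lambda$. It is fixed by the Galois group and by the reflections in the roots of $G_h$. Lift it to $y\in\Lambda$ with the same invariance. Then $\langle\alpha,y\rangle=0$ if and only if $\alpha(h)=1$. So $G_h$ is the centralizer in $L$ of a $k$-rational multiple of $y$.
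\end{proof}

\begin{lemma}\label{good}
Let $S$ be a maximal torus of $G$. The map $h\mapsto h^{[n]}$ is a homomorphism $S\to\tG$ with kernel $S[n]$. A lift of $g\in S$ is central in $\tilde S$ if and only if $g\in S^n$.
\end{lemma}
\begin{proof}
Commutators in $\tilde S$ lie in $\mu_n$ and $n$ is odd, so the map is a homomorphism. By Lemma \ref{levi}, an element of $S[n]$ is conjugate to $y(u)$ with $y\in Y$ and $u\in\mu_n$. The pullback of the cover by $y$ has cocycle $(a,b)_n^{Q(y)}$, and $(u,u)_n=(u,-1)_n=1$. So this cocycle is trivial on the group generated by $u$, and $y(u)^{[n]}=1$.

The commutator pairing on $S/S^n\subset H^1(F,S[n])$ is the cup product composed with $B$; see \cite{Del,We}. The group $H^1(F,S)$ is killed by $|W|$, so this inclusion is an equality. By (H), the form $B$ makes $S[n]$ self-dual. Tate duality shows that the pairing is perfect.
\end{proof}

This justifies the convention of the introduction. It also shows that $Z^n$ lifts canonically to a central subgroup of $\tG$.

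\subsection{Characters of covering groups}
Let $\cH(G)=C_c^\infty(G)$, and let $\cH(\tG)$ be the space of antigenuine test functions on $\tG$, integrated against the Haar measure of $G$. For regular $g$ put
\[
J_f(g)=|D(g)|^{1/2}\int_{G_g\backslash G}f(x^{-1}gx)\,dx .
\]
On $\tG$ we take $g$ to be an $n$-th power, with its canonical lift. A function $f$ is \emph{cuspidal} if $J_f$ vanishes off the elliptic set. Let $\hat R\supset R$ be the space of sums of irreducible representations that are finite in each Bernstein component. Its elements are invariant distributions.

Let $\omega$ be a unitary character of $Z$ trivial on $Z[n]$. We write $R_\omega(G)$ for the span of the representations with central character $\omega$ on $Z$, and $R_\omega(\tG)$ for the span of those on which $a^{[n]}$ acts by $\omega(a)$ for $a\in Z$. On these spaces the elliptic pairing is
\[
\langle\rho,\rho'\rangle=\sum_{S\ \mathrm{elliptic}}|N_G(S)/S|^{-1}\int\Phi_\rho\overline{\Phi_{\rho'}} .
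\]
The sum is over conjugacy classes of maximal tori. The integral is over $S/Z$ for $G$ and over $S/Z^n$ for $\tG$, with total volume $1$.

We use the following standard facts, for $G$, $\tG$ and their Levi subgroups. For linear groups see \cite{Cas,BDK,Kaz,A93}. For covers, Li \cite{Li2,Li4} proves the regularity of characters, the Plancherel formula, the local trace formula, density and the trace Paley--Wiener theorem, and the linear proofs of the remaining statements apply unchanged.

\begin{itemize}
\item[(F1)] Characters are locally integrable and have germ expansions. If a regular element $m\in M$ contracts $\fr n$, then $\Phi_\rho(m)=\Phi_{r_P\rho}(m)$.
\item[(F2)] We have $J_f=0$ if and only if all traces of $f$ vanish. Each Bernstein component of $R$ is spanned by finitely many families $i_M(\sigma\otimes\chi)$, with $\chi$ unramified. A linear form on $R$ that is supported on finitely many components and regular on all such families is the trace of a test function.
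\item[(F3)] A virtual representation whose character vanishes on the elliptic set is a combination of properly induced ones. A function is cuspidal if and only if it has trace zero on all properly induced representations. On the elliptic set, the functions $\overline{\Phi_\rho}$ with $\rho\in R_\omega$ are exactly the averages over the centre, against $\omega$, of the $J_f$ with $f$ cuspidal.
\item[(F4)] Irreducible representations with different cuspidal supports are orthogonal, and the discrete series are orthonormal. The coefficient of the zero orbit in the expansion of $\rho\in R_\omega$ at the identity is
\[
c_0(\rho)=\kappa\sum_{\sigma\ \mathrm{discrete}}\langle\rho,\sigma\rangle\,d(\sigma),
\]
where $d$ is the formal degree. The real constant $\kappa\ne0$ has the same sign for $G$ and $\tG$, and the same value if $Z=1$.
\end{itemize}

The formula in (F4) is the Plancherel formula for the cuspidal function attached to $\rho$ by (F3). The constant comes from the Shalika germ of the zero orbit, which depends only on the Lie algebra.

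\begin{lemma}\label{vanish}
Let $\rho\in R(\tG)$ have character zero on the elliptic set. Suppose that $\Phi_\rho(ma^j)\to0$ as $j\to+\infty$, for every proper $P=MN$, every regular $m\in M$ and every $a\in Z_M^n$ contracting $\fr n$. Then $\rho=0$.
\end{lemma}
\begin{proof}
By (F3), $\rho=\sum_M i_M\sigma_M$, with $M$ running over the conjugacy classes of proper Levi subgroups. We may assume that $\sigma_M$ is invariant under $N_G(M)$. Let $M$ have maximal dimension of split derived torus among those with $\sigma_M\neq0$. On the elliptic set of $M$, the function $\Phi_\rho$ is a nonzero multiple of $\Phi_{\sigma_M}$.

For elliptic $m\in M$, the function $j\mapsto\Phi_{\sigma_M}(ma^j)$ is a finite sum of exponentials. It tends to zero as $j\to\pm\infty$, by the hypothesis for $P$ and for its opposite. So it vanishes. By (F3), $\sigma_M$ is induced from proper Levi subgroups of $M$. Descending induction gives $\rho=0$.
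\end{proof}

By (F1), the decay hypothesis holds if all proper Jacquet modules vanish. By Casselman's criterion it holds for discrete series. It is preserved by the formula \eqref{lift}.

\section{Transfer questions}

We call $f\in\cH(G)$ a \emph{transfer} of $\tf\in\cH(\tG)$ if
\[
J_f(h)=|n|^{r/2}J_{\tf}(h^n)\qquad\text{whenever $h^n$ is regular.}
\]
The $n$-th power map on a maximal torus has Jacobian $|n|^r$. By the Weyl integration formula, the right side of \eqref{lift} therefore represents the distribution $\tf\mapsto\tr\pi(f)$. Once transfers are known to exist, we define a distribution $\Psi\Sigma$ on $\tG$, for any $\Sigma\in\hat R(G)$, by $\Psi\Sigma(\tf)=\Sigma(f)$.

\subsection{Existence of the transfer}

\begin{proposition}\label{transfer}
\begin{enumerate}
\item Every $\tf\in\cH(\tG)$ has a transfer.
\item If $f\in\cH(G)$ is cuspidal and $J_f$ is invariant under $Z[n]$, then $f$ is a transfer of a cuspidal function.
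\end{enumerate}
\end{proposition}
\begin{proof}
We use the local characterization of orbital integrals \cite[Lemma 2.2.A]{LS}. An invariant function with bounded support on each maximal torus is an orbital integral if, near each semisimple element, it is one on the Lie algebra of the centralizer. The proof, by descent and a partition of unity, also applies to $\tG$ near a lift that is fixed by its centralizer.

For part 1, fix a semisimple $h_0$ and put $H=G_{h_0}$ and $L=G_{h_0^n}$. The commutator with $h_0^{[n]}$ is a character of $L$ which is trivial on $H$ and on unipotent subgroups. These generate $L$, by Lemma \ref{levi}. So $L$ fixes $h_0^{[n]}$. Harish-Chandra descent gives $\phi\in C_c^\infty(\fr l)$ with
\[
J_{\tf}\bigl((h_0\exp X)^n\bigr)=J^L_\phi(nX)\qquad(X\in\fr h\ \text{small}).
\]
Since $H$ is a Levi subgroup of $L$, the right side is the normalized orbital integral at $nX$ of the constant term of $\phi$ on $\fr h$. This proves part 1.

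For part 2, put $\tilde J(h^n)=|n|^{-r/2}J_f(h)$ for elliptic $h$, and $\tilde J=0$ elsewhere. This is well defined by Lemma \ref{levi}. Fix a semisimple $g_0$ with centralizer $L$. Suppose that $g_0\exp X=h^n$ is regular elliptic, with $X\in\fr l$ small. Then $h_0=h\exp(-X/n)$ is an $n$-th root of $g_0$. The Levi subgroup $G_{h_0}$ of $L$ contains an elliptic torus, so it equals $L$. Hence $h_0$ is central in $L$, and is unique up to $Z[n]$. So near $g_0$ either $\tilde J$ vanishes, or
\[
\tilde J(g_0\exp X)=|n|^{-r/2}J_f\bigl(h_0\exp(X/n)\bigr)
\]
for all small $X$. The latter is an orbital integral on $\fr l$.
\end{proof}

\begin{corollary}\label{elliptic}
Formula \eqref{lift} is an isometric bijection between the restrictions to the elliptic set of the characters in $R_\omega(G)$ and in $R_\omega(\tG)$.
\end{corollary}
\begin{proof}
Bijectivity follows from Proposition \ref{transfer} and (F3). For elliptic $S$, the lift takes the value $n^z|n|^{-r/2}\Phi_\pi(h)$ at $h^n$. The power map is an isomorphism $S/Z\to S^n/Z^n$, and $[S:S^n]=n^{2z}|n|^{-r}$. So the pairing is preserved.
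\end{proof}

\subsection{The unit element}

\begin{proposition}\label{unit}
Suppose that $p\nmid n$ and that the cover splits over a hyperspecial subgroup $K$, of volume $1$. Let $\tilde 1_K$ be the antigenuine function supported above $K$ and equal to $1$ on the splitting. Then $1_K$ is a transfer of $\tilde1_K$.
\end{proposition}
\begin{proof}
Both orbital integrals vanish unless $h$ is compact. Write $h=su$ for its topological Jordan decomposition, so that $h^n=s^nu^n$. Both also vanish unless $s^n$ has a conjugate in $K$, so we assume that $s^n\in K$.

By \cite[Proposition 7.1]{Kot}, $K_L=K\cap L$ is hyperspecial in $L=G_{s^n}$, and the conjugates of $s^n$ in $K$ form one $K$-orbit. After conjugating $h$ in $L$, we may assume that $K_H=K\cap H$ is hyperspecial in the Levi subgroup $H=G_s$ of $L$. Then $s$, being compact and central in $H$, lies in $K_H$.

The element $s^{[n]}$ lies in the splitting of $K$, and $L$ fixes it, as in the proof of Proposition \ref{transfer}. The element $u^{[n]}$ is topologically unipotent in $\tG$, so any conjugate of it lying above $K$ lies in the splitting. Therefore
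\[
J_{\tilde1_K}(h^n)=J^L_{1_{K_L}}(u^n)=J^H_{1_{K_H}}(u^n)=J^H_{1_{K_H}}(u)=J_{1_K}(h).
\]
The first and last equalities follow from the quoted result, and the second is parabolic descent. For the third, note that $u$ and $u^n$ generate the same closed subgroup and have the same discriminant in absolute value.
\end{proof}

\subsection{Supercusp forms}
A test function $f$ is a \emph{supercusp form} if $\int_Nf(xuy)\,du=0$ for all $x,y$ and all unipotent radicals $N$ of proper parabolic subgroups.

\begin{lemma}\label{cusp}
Let $\gamma\in G$ be elliptic, with $\gamma^n$ regular. There are supercusp forms $\tf$, supported above arbitrarily small neighbourhoods of $\gamma^n$, with $J_{\tf}(\gamma^n)\ne0$. They can be chosen to have a transfer that is a supercusp form supported arbitrarily near $\gamma Z[n]$.
\end{lemma}
\begin{proof}
Let $S=G_\gamma$ and write $\fr g=\fr s\oplus\fr q$, with $\fr q$ stable under $S$. Fix a nontrivial additive character $\psi$, a uniformizer $\varpi$, and a regular element $\xi\in\fr g^*$ vanishing on $\fr q$. Choose a lattice $\Lambda=\Lambda_{\fr s}\oplus\Lambda_{\fr q}$ so large that $\xi+\Lambda^\perp$ consists of regular elliptic elements.

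For large $j$, the formula $\chi(\exp\varpi^jX)=\psi(\xi(X))$ defines a character of $K=\exp(\varpi^j\Lambda)$. It is nontrivial on $K\cap N$ for every $N$, because $\xi+\Lambda^\perp$ does not meet $\fr n^\perp$. So the antigenuine function $\tf$ supported above $\gamma^nK$, with $\tf(\gamma^{[n]}x)=\chi(x)$ for $x\in K$, is a supercusp form.

The conjugation map $S\backslash G\times S\to G$ is an analytic isomorphism near $(1,\gamma^n)$, and its derivative maps the tangent space of $S\backslash G$ onto $\fr q$. For large $j$ its quadratic terms are invisible to $\chi$. Hence $J_{\tf}$ is supported on the classes of the elements $\gamma^n\exp(\varpi^jX)$ with $X\in\Lambda_{\fr s}$, and there it is a positive constant times $\psi(\xi(X))$.

Make the same construction on $G$ with $(\gamma a,\,n\xi,\,n^{-1}\Lambda)$ in place of $(\gamma^n,\xi,\Lambda)$, and sum over $a\in Z[n]=S[n]$. A multiple of the result is a transfer of $\tf$.
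\end{proof}

\section{Proof of Theorem \ref{A}}

We use induction on the semisimple rank. For a torus the theorem follows from the Stone--von Neumann theorem: $\Psi\chi$ is irreducible if $\chi$ is trivial on $T[n]$, and zero otherwise. We assume the theorem for the proper Levi subgroups of $G$.

If $f$ is a transfer of $\tf$, the constant term $f^P$ is a transfer of $\tf^P$. Hence $\Psi$ commutes with $i_M$, and the lifts of properly induced representations lie in $R(\tG)$. For a character $\chi$ of $G$ we have
\begin{equation}\label{twist}
\Psi(\pi\otimes\chi^n)=\Psi\pi\otimes\chi .
\end{equation}
Also $\Psi\pi=0$ if $\pi$ has a central character that is nontrivial on $Z[n]$.

\subsection{A bound on the depth}

\begin{lemma}\label{depth}
Let $\tilde{\fr s}$ be a Bernstein component of $\tG$. There is a finite set $\fr S$ of Bernstein components of $G$ such that $\tr\pi(f)=0$ whenever $\pi$ lies outside $\fr S$ and $f$ is a transfer of a function in $\cH(\tG)_{\tilde{\fr s}}$.
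\end{lemma}
\begin{proof}
Modulo commutators, all functions in $\cH(\tG)_{\tilde{\fr s}}$ are bi-invariant under one open subgroup. So let $\tf$ range over the functions of a fixed level. Let $1_P$ be the characteristic function of the elements of $M$ that contract $\fr n$ and are compact modulo $Z_M$. The Weyl integration formula and (F1) give Clozel's formula \cite{Clo}, on both groups:
\begin{equation}\label{clozel}
\tr\rho(f)=\sum_{P\ \mathrm{standard}}\tr(r_P\rho)(1_Pf^P).
\end{equation}

We claim that the orbital integrals of the functions $1_P\tf^P$ lie in the span of the $Z_M^n$-translates of finitely many. This is Howe's finiteness property, and we recall Clozel's proof. The $\tf^P$ have bounded level, and $1_P$ differs from the function $1_M$ of the group $M$ by a factor that preserves levels. By induction, it is enough to treat $P=G$.

By \eqref{clozel} and the claim for proper $P$, the traces of $1_G\tf$ vanish outside a fixed finite set of components. Let $G^1$ be the subgroup generated by the compact subgroups. Translating by $Z^n$, we may assume that $\tf$ is supported above one of finitely many cosets of $G^1$. On the elements of such a coset that are compact modulo $Z$, the character of $i_M(\sigma\otimes\chi)$ depends on $\chi$ only through a scalar. So the claim follows from (F2).

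Now $1_P(h)=1_P(h^n)$, so $1_Pf^P$ is a transfer of $1_P\tf^P$. By the claim, it has the same orbital integrals as a function of bounded level on $M$. Formula \eqref{clozel} for $G$ proves the lemma.
\end{proof}

\subsection{The global argument}

\begin{proposition}\label{global}
Let $f_0\in\cH(G)$. Suppose that $J_{f_0}$ is invariant under $Z[n]$ and is not identically zero on the elliptic set. Then there is $\Sigma\in\hat R(G)$ with $\Psi\Sigma\in\hat R(\tG)$ and $\Sigma(f_0)\ne0$.
\end{proposition}
\begin{proof}
\emph{Step 1: the number field.} Choose a dense number field $k_1\subset F$ containing $\mu_n$. Choose $\gamma\in G(k_1)$, elliptic over $F$, with $\gamma^n$ regular and $J_{f_0}(\gamma)\neq0$. Let $S=G_\gamma$, and let $E\subset\bar F$ be its splitting field. Replacing $k_1$ by $E\cap F$, we get $\mathrm{Gal}(E/k_1)=\mathrm{Gal}(EF/F)$.

Let $k$ be a quadratic extension of $k_1$ in which the place given by $F$ splits into $v_0$ and $v_1$. Both completions are $F$. The decomposition group at $v_0$ is the whole Galois group $\Gamma$ of the splitting field of $S$ over $k$. The field $k$ is totally complex, since $n\geq3$. The adelic cover attached to $Q$ splits over $G(k)$, and under this splitting the $n$-th power of $\gamma'\in G(k)$ goes to $(\gamma_v'^{[n]})_v$.

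\emph{Step 2: the test functions.} For $v\neq v_0$ we choose a function $\tf_v$ and a transfer $f_v$. Let $V$ be a finite set of places, containing $v_0$, $v_1$ and the infinite places, outside which Proposition \ref{unit} applies, $\gamma$ is integral and $D(\gamma^n)$ is a unit.
\begin{itemize}
\item Outside $V$ we take the units.
\item At $v_1$ we take the pair given by Lemma \ref{cusp}.
\item At the other finite places of $V$, we take $\tf_v$ whose orbital integral is nonzero at $\gamma^n$ and zero on the other classes in its stable class.
\item At infinity the cover splits. By \cite{CD}, the normalized orbital integrals of $K_\infty$-finite functions are the Weyl-invariant elements of $C_c^\infty(T_\infty)$ that are finite under the maximal compact subgroup of $T_\infty$. So there is a $K_\infty$-finite pair with $J_{\tf_\infty}\ge0$ and $J_{\tf_\infty}(\gamma^n)>0$.
\end{itemize}

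\emph{Step 3: the comparison.} Let $A\cong\mathbb R_{>0}^z$ be the usual central subgroup at infinity. For any $f_{v_0}$, the function $f=\otimes f_v$ is a supercusp form at $v_1$ with regular elliptic support. The simple trace formula of Deligne and Kazhdan gives
\begin{equation}\label{tf}
\sum_{\Pi}m(\Pi)\tr\Pi(f)=\sum_{\{\gamma'\}}\vol\bigl(AG_{\gamma'}(k)\backslash G_{\gamma'}(\A)\bigr)\int_AJ_f(a\gamma')\,da .
\end{equation}
Here $\Pi$ runs over the cuspidal representations trivial on $A$, and $\gamma'$ over the regular elliptic classes in $G(k)$. The same formula holds for the cover, with the same proof (compare \cite{FK}).

On the cover, by Lemma \ref{good}, a class $\delta$ contributes only if $\delta$ is an $n$-th power in $G_\delta(k_v)$ for all $v$. By Kummer theory and Chebotarev's theorem, $\delta$ is then an $n$-th power over the splitting field of $G_\delta$. That field has degree prime to $n$, so taking norms shows that $\delta\in G_\delta(k)^n$.

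By Lemma \ref{levi}, $\delta$ has $n^z$ roots of order $n$ in $G(k)$, that is, $n^z$ solutions of $\gamma'^n=\delta$. They are pairwise non-conjugate and have the same centralizer as $\delta$. The factor $n^z$ cancels the Jacobian of $a\mapsto a^n$ on $A$, and $\prod_v|n|_v=1$. So if $f_{v_0}$ is a transfer of $\tf_{v_0}$, the two geometric sides agree, and hence
\begin{equation}\label{spec}
\sum_\Pi m(\Pi)\tr\Pi(f)=\sum_{\tilde\Pi}m(\tilde\Pi)\tr\tilde\Pi(\tf).
\end{equation}

\emph{Step 4: separating infinitesimal characters.} Apply to $f_\infty$ one of Arthur's multipliers \cite{A83}, acting on the infinitesimal character $\nu$ by $\hat\alpha(\nu)$. Apply to $\tf_\infty$ the multiplier $\hat\alpha(n\nu)$. The new functions still match, as one sees from their traces on principal series. So \eqref{spec} gives $\sum_\nu\hat\alpha(\nu)b(\nu)=0$, where
\[
b(\nu)=\sum_{\nu_\Pi=\nu}m(\Pi)\tr\Pi(f)-\sum_{n\nu_{\tilde\Pi}=\nu}m(\tilde\Pi)\tr\tilde\Pi(\tf).
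\]
The function $b$ is summable. As the level and $K_\infty$-types are fixed, its support is a discrete set with bounded real part.

Fix $\nu_0$ and a smooth multiplier $\alpha$ with $\hat\alpha(\nu_0)=1$. Then $|\hat\alpha|<1/2$ at all but finitely many points of the support. Choose an invariant polynomial $p_0$ equal to $1$ at $\nu_0$ and to $0$ at the other exceptional points. Using the multipliers $p_0\hat\alpha^j$ and letting $j\to\infty$, we get $b(\nu_0)=0$.

Put
\[
\Sigma_\nu=\sum_{\nu_\Pi=\nu}m(\Pi)\tr\Pi^{v_0}(f^{v_0})\,\Pi_{v_0}.
\]
There are finitely many cuspidal representations of given level, $K_\infty$-type and infinitesimal character, on either group. So $\Sigma_\nu\in\hat R(G)$, and the vanishing of $b(\nu)$ for all $\tf_{v_0}$ says that $\Psi\Sigma_\nu\in\hat R(\tG)$.

\emph{Step 5: non-vanishing.} Take $f_{v_0}=f_0$. It remains to make \eqref{tf} nonzero, for then $\Sigma_\nu(f_0)\ne0$ for some $\nu$. Only finitely many classes $\gamma'$ can contribute. By shrinking the support at $v_1$, we arrange that each of them is conjugate at $v_1$ to an element of $\gamma Z[n]$. All the $J_{f_v}$ are invariant under $Z[n]$, so we may suppose that $\gamma'$ is conjugate to $\gamma$ at $v_1$. Then it is stably conjugate to $\gamma$.

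By Step 2 and \cite[Proposition 7.1]{Kot}, $\gamma'$ is conjugate to $\gamma$ at every $v\ne v_0$. By Tate--Nakayama duality, the local components of its invariant in $H^1(k,S)$ have sum zero in $\hat H^{-1}(\Gamma,X_*(S))$. But $H^1(k_{v_0},S)$ maps isomorphically to this group, by Step 1. So $\gamma'$ is conjugate to $\gamma$ at $v_0$ too. Thus every contributing class gives a positive multiple of the term of $\gamma$, which is nonzero.
\end{proof}

\subsection{Completion of the proof}
\emph{The lift lies in $\hat R(\tG)$.} Fix $\tilde{\fr s}$, and let $\fr S$ be as in Lemma \ref{depth}. Let $\cB\subset R(G)_{\fr S}$ consist of the $\Sigma$ such that $\Psi\Sigma$ agrees on $\cH(\tG)_{\tilde{\fr s}}$ with a virtual character. We show that $\cB=R(G)_{\fr S}$.

The space $\cB$ contains the properly induced representations. It is stable under unramified twists, by \eqref{twist}. It is also stable under the action of $Z$, so it is the sum of its eigenspaces $\cB_\omega$. Suppose that $\cB_\omega\neq R_\omega(G)_{\fr S}$ for some $\omega$. Then $\omega$ is trivial on $Z[n]$, and we may take it unitary.

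Choose a nonzero linear form $\lambda$ on $R_\omega(G)_{\fr S}/\cB_\omega$. We may take it to be an eigenvector for the finite group of unramified characters trivial on $Z$. So for some $x\in G$ we have
\[
\lambda(\pi\otimes\chi)=\chi(x)\lambda(\pi)
\]
for these $\chi$. Extend $\lambda$ to all unramified twists by this formula, and by zero on all other irreducible representations. The extension kills $\cB$ and all properly induced representations. By (F2) and (F3), it is the trace of a cuspidal function $f_0$ with $J_{f_0}\neq0$, and $J_{f_0}$ is invariant under $Z[n]$.

Let $\Sigma$ be given by Proposition \ref{global}. By Lemma \ref{depth}, its projection to $\fr S$ lies in $\cB$. Yet $\lambda$ does not kill this projection, a contradiction. Hence $\Psi\pi\in\hat R(\tG)$ for every $\pi\in R(G)$.

\emph{Jacquet functors.} Let $P$ be proper, let $\phi\in\cH(\tilde M)$, and let $a\in Z_M^n$ contract $\fr n$. Let $\phi_j$ be the translate of $\phi$ by $a^j$. For large $j$ it is supported on contracting elements. So there is $\tf$ whose orbital integrals are supported on the conjugates of these elements and agree there with those of $\phi_j$. By (F1) for both groups,
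\[
(r_P\Psi\pi)(\phi_j)=(\Psi\pi)(\tf)=(\Psi r_P\pi)(\phi_j).
\]
Both ends are finite sums of exponentials in $j$, so they agree at $j=0$. Thus $r_P\Psi\pi=\Psi r_P\pi$.

\emph{Finiteness.} We may assume that $\pi\in R_\omega(G)$. Write $\Psi\pi=\sum\rho_{\tilde{\fr s}}$, one term for each component. By induction $\Psi r_P\pi$ is a finite sum, so almost all $\rho_{\tilde{\fr s}}$ have zero proper Jacquet modules. By Corollary \ref{elliptic}, $\Psi\pi$ agrees on the elliptic set with some $\rho'\in R_\omega(\tG)$. Evaluating on the cuspidal function attached to $\rho_{\tilde{\fr s}}$ by (F3), and using (F4), we get $\langle\rho_{\tilde{\fr s}},\rho_{\tilde{\fr s}}\rangle=\langle\rho',\rho_{\tilde{\fr s}}\rangle$. This is zero for almost all $\tilde{\fr s}$. By Lemma \ref{vanish}, almost all $\rho_{\tilde{\fr s}}$ vanish.

\emph{Surjectivity.} Let $\tpi$ be irreducible and genuine. By \eqref{twist} we may assume that $\tpi\in R_\omega(\tG)$. By Corollary \ref{elliptic}, it agrees on the elliptic set with some $\Psi\pi$. The difference is properly induced by (F3), so it lies in the image of $\Psi$ by induction.

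The assertion on the pairing is Corollary \ref{elliptic}. Uniqueness is the linear independence of characters. \qed

\section{Proof of Theorem \ref{B}}

In this section $p\nmid n$. Let $\pi$ be a discrete series representation with central character $\omega$ trivial on $Z[n]$. The main step is the following.

\begin{proposition}\label{integer}
For every irreducible $\tpi\in R_\omega(\tG)$, the number $\langle\Psi\pi,\tpi\rangle$ is an integer.
\end{proposition}

\subsection{Removing the centre}
Let $G_0$ be the derived group. The sum of $Y^W$ and the coroot lattice is orthogonal and has index prime to $n$ in $Y$. So $Z\to G/G_0$ is an isogeny of degree prime to $n$, and $B$ is nondegenerate modulo $n$ on $Y^W$.

Write $\omega=\omega_1^n$. The restriction of $\omega_1$ to $Z\cap G_0$ extends to a character $\omega_2$ of $Z$ of finite order prime to $n$, and $\omega_1\omega_2^{-1}$ extends to $G$. By \eqref{twist} we may therefore assume that $\omega$ has finite order prime to $n$. Put $Z_1=\ker\omega$ and $\bar G=G/Z_1$. The centre of $\bar G$ is finite, of order prime to $n$.

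Let $G'\subset G$ be the inverse image of the $n$-th powers in $G/G_0$. Then $G=Z_1G'$ and $Z_1\cap G'=Z_1^n$, so $\tG'/Z_1^n$ is an $n$-fold cover of $\bar G$. The group $\tilde Z$ commutes with $\tG'$, and it is a Heisenberg group whose genuine irreducible representations have dimension $n^z$. So $\tpi$ restricts on $\tG'$ to $n^z$ copies of a representation $\tpi'$ of this cover of $\bar G$.

Call a compact element of $\bar G$ \emph{$n$-regular} if its pro-order is prime to $n$. Such an element satisfies $|D(h^n)|=|D(h)|$. Elliptic elements are $n$-regular, by Lemma \ref{levi}. Put $\Theta'(h)=\Theta_{\tpi'}(h^{[n]})$ for $n$-regular $h$, and $\Theta'(h)=0$ otherwise. The computation in Corollary \ref{elliptic} gives
\begin{equation}\label{pair}
\langle\Psi\pi,\tpi\rangle=\sum_{S\ \mathrm{elliptic}}|N_G(S)/S|^{-1}\int_{S/Z}|D|\,\Theta_\pi\overline{\Theta'} .
\end{equation}

\subsection{Euler--Poincar\'e functions and Adams operations}
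Let $\sigma$ run over representatives for the facets of the reduced building. Let $K_\sigma\subset\bar G$ be the stabilizer and $\epsilon_\sigma$ its orientation character. Let $U_\sigma$ be the normal pro-$p$ subgroup of Schneider and Stuhler, of sufficiently large level. For $\Xi\in R_\omega(G)$, let $\chi_{\Xi,\sigma}$ be the character of $\Gamma_\sigma=K_\sigma/U_\sigma$ on $\Xi^{U_\sigma}$. Put
\[
f_\Xi=\sum_\sigma(-1)^{\dim\sigma}\vol(K_\sigma)^{-1}\epsilon_\sigma\overline{\chi_{\Xi,\sigma}} .
\]
By \cite[\S III.4]{SS}, the orbital integrals of $f_\Xi$ are $\overline{\Theta_\Xi}$ on the regular elliptic set and zero on the other regular elements. Moreover $f_\pi(1)=d(\pi)$, and an irreducible representation on which $f_\pi$ has nonzero trace has the same cuspidal support as $\pi$.

The group $U_\sigma$ lifts uniquely to the cover. The function
\[
\psi_\sigma(h)=\tr\bigl(h^{[n]}\mid\tpi'^{\,U_\sigma}\bigr)
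\]
is the $n$-th Adams operation applied to a genuine character of a central extension of $\Gamma_\sigma$ by $\mu_n$. So it is a virtual character of $\Gamma_\sigma$, with integer coefficients.

If $h\in K_\sigma$ is $n$-regular, the $n$-th power map is a bijection $hU_\sigma\to h^nU_\sigma$ at every finite level, so it preserves measure. Thus $\Theta'$ is integrable on $hU_\sigma$, with mean $\psi_\sigma(h)$. Suppose that $\Xi$ agrees with $\pi$ on the elliptic set. Integrating $f_\Xi\Theta'$ over $\bar G$ and using \eqref{pair}, we get
\begin{equation}\label{adams}
\overline{\langle\Psi\pi,\tpi\rangle}=\sum_\sigma\frac{(-1)^{\dim\sigma}}{|\Gamma_\sigma|}\sum_{\substack{h\in\Gamma_\sigma\\ n\text{-regular}}}\epsilon_\sigma(h)\,\overline{\chi_{\Xi,\sigma}(h)}\,\psi_\sigma(h).
\end{equation}
By Brauer's theorem, the characteristic function of the $n$-regular elements of a finite group is a $\Z[1/n]$-combination of characters. Taking $\Xi=\pi$ gives
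\begin{equation}\label{first}
\langle\Psi\pi,\tpi\rangle\in\Z[1/n].
\end{equation}
We now look for a better choice of $\Xi$.

\subsection{Smith theory}
Fix a prime $\ell\mid n$ and identify $\C$ with $\bar{\mathbb Q}_\ell$. A representation is \emph{integral} if it has a stable admissible $\bar\Z_\ell$-lattice. By \cite{DHKM}, an irreducible representation is integral if and only if its supercuspidal support is integral.

\begin{lemma}\label{integral}
The representation $\pi$ is integral.
\end{lemma}
\begin{proof}
By \cite{BH} and Selberg's lemma, $G_0$ has a torsion-free cocompact lattice. Its image $\Delta$ is such a lattice in $\bar G$. Since $f_\pi$ is supported on compact elements, its trace on $C^\infty(\Delta\backslash\bar G)$ is $\vol(\Delta\backslash\bar G)\,d(\pi)\neq0$. So some constituent of this integral representation has the same cuspidal support as $\pi$.
\end{proof}

\begin{lemma}\label{smith}
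Let $\rho$ be an irreducible integral representation of $\bar G$. Let $h\in\bar G$ be regular and compact, with pro-order divisible by $\ell$, and let $t$ be an element of order $\ell$ in the closure of $\langle h\rangle$. Then $M=G_t$ is a proper Levi subgroup, and $\Theta_\rho(h)=\Theta_{r_P\rho}(h)$ for every $P=MN$.
\end{lemma}
\begin{proof}
The first assertion follows from Lemma \ref{levi}, since $t$ is not central. Choose a compact open pro-$p$ subgroup $U=U_{\bar N}U_MU_N$ normalized by $h$. Take it so small that the two characters at $h$ are the traces of $h$ on $\rho^U$ and on $(r_P\rho)^{U_M}$. Let $a\in Z_M$ contract $\fr n$ sufficiently. With $e_U$ the idempotent of $U$, put
\[
\tau=e_Uae_U,\qquad \tau'=e_Ua^{-1}e_U .
\]
These operators commute with $h$ and preserve a lattice $\mathcal V\subset\rho^U$ that is stable under $h$.

Decompose $\mathcal V=\mathcal V_0\oplus\mathcal V_1$, with $\tau$ nilpotent modulo the maximal ideal on $\mathcal V_0$ and invertible on $\mathcal V_1$. Replacing $a$ by a power, we may assume that $\tau$ is zero on the reduction of $\mathcal V_0$. The supercuspidal support of $\rho$ is integral, so the eigenvalues of $a$ on $r_P\rho$ are units. By Jacquet's lemma, $\mathcal V_1\otimes\bar{\mathbb Q}_\ell\cong(r_P\rho)^{U_M}$ compatibly with $h$. It remains to show that $h$ has trace zero on $\mathcal V_0$.

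Let $\mathcal X=a^{-1}U_Na/U_N$. The Iwahori decomposition gives
\[
|\mathcal X|\,\tau'\tau=\sum_{x\in\mathcal X}e_Uxe_U .
\]
The element $t$ has order $\ell\neq p$ and fixes no nontrivial element of $N$. So it fixes only the trivial coset in $\mathcal X$, and the right side has the form $1+\sum_{i=0}^{\ell-1}t^iyt^{-i}$ with $y\in\mathrm{End}(\mathcal V)$.

Compressing to $\mathcal V_0$, we obtain $y_0\in\mathrm{End}(\mathcal V_0)$ such that $\sum t^iy_0t^{-i}$ is congruent to $-1$, and hence invertible. By Higman's criterion, $\mathcal V_0$ is projective over $\langle t\rangle$. It is therefore projective over the cyclic group generated by the $\ell$-part of $h$. Each eigenspace of the prime-to-$\ell$ part of $h$ is free over that cyclic group, so $h$ has trace zero.
\end{proof}

\begin{lemma}\label{xi}
There is a $\Z[1/|W|]$-combination $\Xi$ of representations that agrees with $\pi$ on the elliptic set, and whose character vanishes at every regular compact element of $\bar G$ that is not $n$-regular.
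\end{lemma}
\begin{proof}
We first note that, on the compact elements of $M/Z_1$, the character of $r_P\pi$ depends only on $M$ and not on $P$. Two adjacent parabolic subgroups are opposite inside a larger Levi subgroup $L$. So it is enough to compare $r_P\rho$ and $r_{\bar P}\rho$, for $\rho\in R(L)$, on elements compact modulo $Z_L$. Twisting inducing data by positive characters changes both by the same factor on such elements. By the Langlands classification we may thus take $\rho$ unitary. Then $r_{\bar P}\rho$ is the conjugate dual of $r_P\rho$, and the two characters agree there.

Next we choose $a_M\in\Z[1/|W|]$, for the conjugacy classes of Levi subgroups $M$. We require that the virtual $W$-set $\sum a_M[W/W_M]$ have one point fixed by $W$, and no points fixed by any proper parabolic subgroup. These equations are triangular, with diagonal entries $|N_W(W_M)/W_M|$. So they have a solution, and $a_G=1$. For $L\neq G$, the restriction of this virtual set to $W_L$ is zero, because all its stabilizers are parabolic.

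Put $\Xi=\sum a_M\,i_Mr_P\pi$, with any choice of $P$ for each $M$. It agrees with $\pi$ on the elliptic set. Let $P'$ be a parabolic subgroup with Levi factor $L\neq G$. Consider the additive map sending the $W_L$-set $W_L/W_{M'}$ to the character, on compact elements, of the Jacquet module of $\pi$ for $M'$ induced up to $L$. By the geometric lemma and the first paragraph, it sends $W/W_M$ to the character of $r_{P'}i_Mr_P\pi$. Hence $r_{P'}\Xi$ has character zero on compact elements.

All constituents of $\Xi$ have the same cuspidal support as $\pi$. So they are integral at each $\ell\mid n$, by Lemma \ref{integral}. Now apply Lemma \ref{smith}.
\end{proof}

\subsection{Completion of the proof}
Use the $\Xi$ of Lemma \ref{xi} in \eqref{adams}. The value $\chi_{\Xi,\sigma}(h)$ is the mean of $\Theta_\Xi$ over $hU_\sigma$, so it vanishes unless $h$ is $n$-regular. The inner sum may therefore be taken over all of $\Gamma_\sigma$. Each term is then an inner product of characters, with coefficients in $\Z[1/|W|]$. Together with \eqref{first} this proves Proposition \ref{integer}, since $\Z[1/n]\cap\Z[1/|W|]=\Z$.

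Put $c(\tpi)=\langle\Psi\pi,\tpi\rangle$ for the genuine discrete series $\tpi\in R_\omega(\tG)$. These are integers, and $\sum c(\tpi)^2\le\langle\pi,\pi\rangle=1$. For small elliptic $X$, formula \eqref{lift} reads
\[
\Theta_{\Psi\pi}(\exp nX)=n^z\,\Theta_\pi(\exp X).
\]
Comparing the terms of degree zero gives $c_0(\Psi\pi)=n^zc_0(\pi)$. By (F4), $\sum c(\tpi)d(\tpi)$ is a positive multiple of $d(\pi)$, and equals $d(\pi)$ if $Z=1$. So one $c(\tpi)$ equals $1$ and the others vanish. Then $\Psi\pi-\tpi$ has elliptic norm zero, and Lemma \ref{vanish} gives $\Psi\pi=\tpi$.

The map $\pi\mapsto\tpi$ is injective, since $\Psi$ is an isometry. Let $\tpi$ be any genuine discrete series representation, and write $\tpi=\Psi\rho$ with $\rho\in R_\omega(G)$. Then $c_0(\rho)=n^{-z}c_0(\tpi)\ne0$. By (F4), $\langle\rho,\pi\rangle\ne0$ for some discrete series representation $\pi$. Hence $\langle\tpi,\Psi\pi\rangle\neq0$, and $\tpi=\Psi\pi$.

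Finally, $\Psi$ preserves supercuspidality because it commutes with Jacquet functors. \qed

\section{An application: Whittaker models}

We prove Theorem \ref{C}, with no restriction on $p$.

\subsection{Part 1 of Theorem \ref{C}}
Let $X\in\fr g$ be small and regular, with centralizer $S$. The $n$-th roots of $\exp(nX)$ are the elements $\zeta'\exp X$ with $\zeta'\in S[n]$. By Lemma \ref{levi}, each $\zeta'$ is conjugate to some $\zeta\in T[n]$, unique up to $W$. The $\zeta'$ conjugate to a given $\zeta$ correspond bijectively to the $M_\zeta$-classes of elements $X'\in\fr m_\zeta$ that are conjugate to $X$. So \eqref{lift} becomes
\begin{equation}\label{germ}
\Phi_{\Psi\pi}(\exp nX)=|n|^{-r/2}\sum_{\zeta\in T[n]/W}|D_\zeta|^{1/2}\sum_{X'}|D^{M_\zeta}(X')|^{1/2}\,\Theta_\pi(\zeta\exp X').
\end{equation}

The inner sum is the formula for parabolic induction from $\fr m_\zeta$ to $\fr g$. Induction takes the Fourier transform $\hat\mu_{\cO'}$ of a nilpotent orbit to a positive combination of the transforms of the induced orbits \cite[II.1.3]{MW}. A regular orbit $\cO$ occurs only for $\cO'=\cO_\zeta$, and then with coefficient $1$. For regular $\cO$ we also have
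\[
|D(nX)|^{1/2}\hat\mu_\cO(nX)=|D(X)|^{1/2}\hat\mu_{n\cO}(X).
\]
Comparing coefficients in \eqref{germ} shows that the coefficient of $\hat\mu_\cO$ in $\Theta_{\Psi\pi}$ is the stated sum. By \cite[Theorem 4.1.2]{Pat}, this coefficient is $\dim\Wh_\cO(\Psi\pi)$.

\subsection{Part 2 of Theorem \ref{C}}
Let $P_0$ be a Borel subgroup containing $T$, with modulus character $\delta$. Put $\eta_\pm=\Psi(\delta^{\pm1/2})$, two irreducible representations of $\tilde T$. Their central characters are regular and conjugate under $W$. So the Jacquet modules of the constituents of $i_T\eta_+$ partition the $W$-orbit of $\eta_+$ into nonempty subsets. It follows that a combination of these constituents with irreducible Jacquet module is itself an irreducible representation. By a theta representation we mean, as in \cite{KP1}, a constituent of such a principal series with Jacquet module $\eta_-$.

Let $\mathrm{St}$ be the Steinberg representation. Write $\Psi(\mathrm{St})=\rho_0+\rho_1$, where $\rho_0$ collects the constituents of $i_T\eta_+$. By Theorem \ref{A}, $r_{P_0}\rho_0=\eta_+$. So $\rho_0$ is irreducible, and it is square integrable by Casselman's criterion. By (F4) and Corollary \ref{elliptic},
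\[
1=\langle\Psi(\mathrm{St}),\Psi(\mathrm{St})\rangle=1+\langle\rho_1,\rho_1\rangle .
\]
Lemma \ref{vanish} gives $\rho_1=0$. The same argument applies to every Levi subgroup.

The trivial representation is an alternating sum of representations induced from unramified twists of Steinberg representations, all with cuspidal support $\delta^{1/2}$. Hence $\theta=\Psi(\mathbf1)$ is a combination of constituents of $i_T\eta_+$. Since $r_{P_0}\theta=\eta_-$, it is irreducible and is a theta representation.

Finally put $\Theta_\pi=1$ in \eqref{germ}, and use
\[
|D^M(X')|^{1/2}=|n|^{-(\dim M-r)/2}\,|D^M(nX')|^{1/2}.
\]
This gives the formula for $\Theta_\theta$. \qed

\begin{corollary}
The orbits in the character expansion of $\theta$ are exactly those induced from the zero orbits of the $\fr m_\zeta$, for $\zeta\in T[n]$. This description is the same whether or not $p$ divides $n$. Moreover
\[
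\dim\Wh_\cO(\theta)=|n|^{-r/2}\sum_{\zeta\in T[n]/W,\ M_\zeta=T}|D_\zeta|^{1/2}.
\]
Suppose that $G$ is almost simple, with exponents $m_1,\dots,m_r$ and Coxeter number $h$, and that $n=p$. Then
\[
\dim\Wh_\cO(\theta)=|p|^{\frac r2\left(\frac h{p-1}-1\right)}\ \frac1{|W|}\prod_{i=1}^r(p-m_i).
\]
\end{corollary}
\begin{proof}
All coefficients in part 2 of Theorem \ref{C} are positive, so there is no cancellation. This gives the first assertion, and part 1 gives the second.

The stabilizers in $W$ of elements of $T[n]$ are parabolic. So the number of free orbits is the multiplicity of the sign character in $\C[T[n]]$, which is
\[
\frac1{|W|}\sum_{w\in W}\det(w)\,n^{\dim Y^w}=\frac1{|W|}\prod_i(n-m_i).
\]
If $n=p$ and $M_\zeta=T$, each of the $rh$ roots satisfies $|1-\alpha(\zeta)|=|p|^{1/(p-1)}$. The last formula follows.
\end{proof}

For $p\nmid n$ the Whittaker dimension is the number of free orbits, in agreement with \cite{GGK}. For $n=p=h+1$ the last formula gives $1$. For example, the theta representation of the $31$-fold cover of $E_8$ has a unique Whittaker functional in every residual characteristic, including $31$.

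\end{document}
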